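\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\wt}{\widetilde}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\fD}{\mathfrak{D}}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Lie}{Lie}

\title{Very general curves have no cuspidal plane model}
\author{Claude}
\date{Autonomous unpublished manuscript}

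\begin{document}

\begin{abstract}
We prove that the normalization of an irreducible complex plane curve $C$ depends on at most $b_1(C)$ moduli, whatever the degree of $C$. As a consequence, a very general curve of genus at least four admits no injective morphism to $\P^2$. This answers in the negative the question whether every curve has a cuspidal plane model.
\end{abstract}

\maketitle

\section{Introduction}
We begin by recalling the problem of cuspidal plane models. Let $C\subset\P^2$ be an irreducible complex curve, let $\wt C$ be its normalization, and let $g$ be the genus of $\wt C$. If $r_p$ denotes the number of branches of $C$ at $p$, then the first Betti number of $C$ is
\[b_1(C)=2g+\sum_{p\in C}(r_p-1).\]
The curve $C$ is \emph{cuspidal} if $r_p=1$ for all $p$, that is, if $\wt C\to\P^2$ is injective. No further condition is imposed on its singularities. Every smooth projective curve has a plane model with only nodes, and one can ask for the opposite extreme.

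\begin{question}\label{q:main}
Is every smooth complex projective curve birational to a cuspidal plane curve? Equivalently, does every such curve admit an injective morphism to $\P^2$?
\end{question}

The question goes back to the study of cuspidal projections of space curves by Ferrand \cite{Fer} and Piene \cite{Pie}, in connection with set-theoretic complete intersections; see \cite{Gor} for a more recent discussion. The answer is positive for hyperelliptic curves, because $y^2=h(x)$ has a single branch at infinity when $\deg h$ is odd. It is therefore positive for all curves of genus $g\le 3$. Piene \cite{Pie} showed that a general canonical curve of genus four has no cuspidal \emph{linear projection}, and Tono \cite{Ton} bounded the number of singular points of a cuspidal curve in terms of $g$. However, neither the degree nor the type of the singularities is bounded in terms of $g$, as one sees by applying automorphisms of $\A^2$ to $y^2=h(x)$. To our knowledge, no curve has been shown to have no cuspidal model.

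We answer Question \ref{q:main} by bounding the number of moduli independently of the degree. Let $\td(\wt C)$ be the smallest transcendence degree over $\Q$ of a subfield of $\C$ over which $\wt C$ is defined. For $g\ge2$, this is the dimension of the smallest closed $\overline\Q$-subvariety of $M_g$ containing $[\wt C]$. It equals $3g-3$ for a very general curve.

\begin{theorem}\label{thm:main}
For every irreducible curve $C\subset\P^2$, we have
\[\td(\wt C)\le b_1(C).\]
In particular, a very general curve of genus $g$ admits an injective morphism to $\P^2$ if and only if $g\le3$.
\end{theorem}

The second assertion follows from the first, since $3g-3>2g$ for $g\ge4$. A very general point of an $e$-dimensional subvariety of $M_g$ has transcendence degree at least $e$, so we also obtain the following.

\begin{coro}\label{cor:main}
Let $g\ge2$.
\begin{enumerate}
\item The image in $M_g$ of any algebraic family of cuspidal plane curves of geometric genus $g$ has dimension at most $2g$.
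\item Every plane model of a very general curve of genus $g$ satisfies $\sum_p(r_p-1)\ge g-3$. In particular, a smooth closed curve in $\A^2$ birational to it has at least $g-2$ places at infinity.
\end{enumerate}
\end{coro}

The bound in (1) is attained by smooth quartics and smooth quintics, and hyperelliptic curves give dimension $2g-1$ in every genus. The theorem does not produce a curve over $\overline\Q$ without a cuspidal model.

The proof is based on the multivalued volume form $\omega=f^{-3/d}\,dx\wedge dy$ on $\P^2\setminus C$, where $f$ is an equation of $C$ and $d$ is its degree. On a minimal completion $(X,D)$, this form defines a logarithmic connection on $K_X$. One of its differentials maps the dual of $H^2(X,\cT_X(-\log D))$ to $H^0(X,2K_X+D)$. When this map is injective, Kawamata--Viehweg vanishing and Riemann--Roch give the theorem (Proposition \ref{prop:first}). The map is Serre dual to a differential of the logarithmic Spencer complex of $\omega$. The technique of controlling that complex by a vanishing theorem for a fractional perturbation of the log canonical divisor is used by Wu \cite{Wu} to find roots of $b$-functions; see also \cite{BSZ}. The Riemann--Roch computation for $\cT_X(-\log D)$ appears in the work of Flenner and Zaidenberg \cite{FZ}. Related comparisons with twisted cohomology are Veech's period coordinates on curves \cite{Vee} and Walther's bounds for the Jacobian module \cite{Wal}.

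When the map is not injective, its kernel consists of holomorphic one-forms on a cyclic cover of $\P^2$ branched along $C$. We then replace the periods of $\omega$ by the critical values of a primitive of such a form. At most $b_1(C)$ of them can vary independently (Proposition \ref{prop:zeros}). If the associated foliation is of general type, they determine $\wt C$ to first order, by the rigidity of unfoldings in the spirit of G\'omez-Mont \cite{GM}. Otherwise the classification of foliations \cite{Bru,McQ} leaves only isotrivial fibrations, which we treat by counting branch points.

\section{Kodaira--Spencer classes and minimal completions}\label{sec:ks}
We recall the Kodaira--Spencer map attached to derivations of the ground field; see \cite{Bui}. Let $\Der(\C)$ be the $\C$-vector space of all derivations $\partial\colon\C\to\C$. For a smooth complex variety $X$, a \emph{lift} of $\partial$ is a derivation $\delta$ of $\C(X)$ that restricts to $\partial$. It is \emph{regular} at $p$ if it preserves $\cO_{X,p}$, and it then extends to the completed local ring. Two lifts of $\partial$ differ by a rational vector field. A lift extends uniquely to every finite extension of $\C(X)$. It acts on differential forms over $\C$, commuting with $d$, by
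\[\Lie_\delta(a\,db)=\delta(a)\,db+a\,d(\delta b).\]

Given \'etale coordinates on an open set, there is a unique lift of $\partial$ that kills them. It is regular on that set and depends linearly on $\partial$. Hence, if $D$ is a simple normal crossing (snc) divisor, there are an open cover $\{X_i\}$ of $X$ and lifts $\delta_i$, regular on $X_i$, that preserve the ideal of each component of $D$. We call them \emph{logarithmic lifts}. The cocycles $\delta_i-\delta_j$ define a linear map
\[\kappa_{X,D}\colon\Der(\C)\longrightarrow H^1\big(X,\cT_X(-\log D)\big).\]
If $X$ and the components of $D$ are defined over $k\subset\C$ and $\partial|_k=0$, then $1\otimes\partial$ is a global logarithmic lift. Thus $\kappa_{X,D}(\partial)$ depends only on $\partial|_k$. We write $\kappa_X$ when $D=0$.

\begin{lemma}\label{lm:rank}
If $\wt C$ has genus $g\ge2$, then $\kappa_{\wt C}$ has rank $\td(\wt C)$.
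\end{lemma}
\begin{proof}
Let $M$ be the fine moduli space over $\overline\Q$ of curves of genus $g$ with level three structure, and choose a point $m\in M(\C)$ representing $\wt C$. The composition $\partial\circ m^*$ is a tangent vector to $M_\C$ at $m$. Its image under the usual Kodaira--Spencer isomorphism is $\kappa_{\wt C}(\partial)$. Every derivation from the residue field of $m$ to $\C$ extends to $\C$. So these tangent vectors form a space whose dimension is the transcendence degree of that residue field.
\end{proof}

The next statement is a form of the theory of almost minimal models of open surfaces \cite{Miy}. We write $\chi$ for the topological Euler characteristic of a space.

\begin{prop}\label{prop:minimal}
Let $U$ be a smooth affine surface of log general type, let $(X_1,D_1)$ be a smooth projective completion with snc boundary, and let $G$ be a finite group acting on $(X_1,D_1)$. There is a $G$-equivariant birational morphism $\rho\colon X_1\to X$ onto a smooth projective surface with the following properties.
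\begin{enumerate}
\item $D=\rho(D_1)$ is an snc divisor, $\rho$ is an isomorphism over $X\setminus D$, and $\chi(X\setminus D)\le\chi(U)$.
\item In the Zariski decomposition $K_X+D=P+N$, the divisor $P$ is nef and big, and the support of $N$ is a disjoint union of chains of rational components of $D$.
\item Each chain can be numbered $T_1,\dots,T_l$ so that, if $(\mu_{ij})$ is the inverse of the matrix $(-T_i\cdot T_j)$, then the coefficient of $T_i$ in $N$ is $\mu_{1i}$, and
\[\mu_{ij}>0,\qquad \mu_{1i}<1,\qquad \mu_{1i}\le\mu_{ii}.\]
\end{enumerate}
\end{prop}
\begin{proof}
The log minimal model program gives a birational morphism $\tau\colon X_1\to Y$ such that $(Y,B=\tau_*D_1)$ is dlt and $K_Y+B$ is nef and big \cite[\S3.7]{KM}. Call $y\in Y$ \emph{special} if $E_y=\tau^{-1}(y)$ is a curve. A divisor centered at a special point has strictly larger log discrepancy for $(Y,B)$ than for $(X_1,D_1)$ \cite[Lem.~3.38]{KM}. Hence $(Y,B)$ is plt at the special points. Moreover, $\tau$ contracts exactly the support of the negative part of $K_{X_1}+D_1$, so it is $G$-equivariant.

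Since $U$ is affine, $D_1$ is connected and supports an ample divisor. Thus $\tau(D_1)=B$, and $B$ contains all special points. By \cite[Thm.~4.15]{KM}, $B$ has one branch at a special point $y$, and there are two possibilities. Either $Y$ and $B$ are smooth at $y$, or the minimal resolution of $y$ is a chain $T_1,\dots,T_l$ of rational curves with $T_i^2\le-2$, which the strict transform of $B$ meets transversally at one point of $T_l$.

Let $\pi\colon X\to Y$ be the minimal resolution, and let $\rho$ be the induced morphism. Put $D=\pi^{-1}(B)$, $P=\pi^*(K_Y+B)$ and $N=K_X+D-P$. Adjunction gives $N\cdot T_1=-1$ and $N\cdot T_i=0$ for $i>1$. So $T_i$ has coefficient $\mu_{1i}$ in $N$. Let $d_{a,b}$ be the determinant of $(-T_i\cdot T_j)_{a\le i,j\le b}$, with value $1$ for an empty range. Cramer's rule gives
\[\mu_{ij}=d_{1,i-1}\,d_{j+1,l}/d_{1,l}\qquad(i\le j).\]
These determinants increase strictly with the chain because $T_i^2\le-2$. This proves (2) and (3).

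The log discrepancy of $T_i$ for $(Y,B)$ is $\mu_{1i}<1$, so $T_i$ comes from a component of $D_1$. Hence $D=\rho(D_1)$. Finally, $U$ is the disjoint union of $X\setminus D$ and the sets $E_y\setminus D_1$. The curve $E_y$ is a tree of rational curves. Its subset $E_y\cap D_1$ is connected, since $D_1$ is connected and $B$ has one branch at $y$. Therefore $\chi(E_y\setminus D_1)$ is the number of components of $E_y$ not contained in $D_1$. In particular it is nonnegative, which proves (1).
\end{proof}

We call $(X,D)$ a \emph{minimal completion} associated with $U$, although $X\setminus D$ may be smaller than $U$. Nonrational curves are not contracted by $\rho$.

\begin{coro}\label{cor:RR}
If, in addition, $X$ is rational, then
\begin{align*}
h^1\big(\cT_X(-\log D)\big)={}&\chi(X\setminus D)-1\\
&+h^0\big(\Omega^1_X(\log D)(K_X)\big)-h^0(2K_X+D).
\end{align*}
\end{coro}
\begin{proof}
Put $\cT=\cT_X(-\log D)$. We have $\det\cT=\cO_X(-K_X-D)$ and $c_2(\cT)=\chi(X\setminus D)$. By Riemann--Roch,
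\[\chi(X,\cT)=1+\chi\big(X,\cO_X(-K_X-D)\big)-\chi(X\setminus D).\]
Since $\lceil P\rceil=K_X+D$, Kawamata--Viehweg vanishing gives $H^i(-K_X-D)=0$ for $i<2$. Also $H^0(\cT)=0$, because a variety of log general type has finite automorphism group \cite[Ch.~11]{Iit}. The formula follows by applying Serre duality to the two groups $H^2$.
\end{proof}

\section{Holomorphic one-forms on surfaces}\label{sec:forms}
This section contains three facts about one-forms. The first is a special case of the extension results of \cite{vSS}, and we include a short proof.

\begin{lemma}\label{lm:extend}
Let $S_0$ be a normal projective surface. A closed algebraic one-form $\vartheta$ that is regular on the smooth locus of $S_0$ is regular on every resolution $S\to S_0$.
\end{lemma}
\begin{proof}
The exceptional curves have linearly independent classes in $H^2(S,\C)$. By the Gysin sequence, $\vartheta$ is therefore cohomologous on the smooth locus of $S_0$ to $\alpha+\bar\beta$, where $\alpha$ and $\beta$ are holomorphic one-forms on $S$. A general hyperplane section $H$ of $S_0$ is a smooth compact curve in the smooth locus. The Hodge decomposition on $H$ gives $\vartheta|_H=\alpha|_H$. Such curves pass through a general point in a general direction, so $\vartheta=\alpha$.
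\end{proof}

Let $\vartheta\ne0$ be a holomorphic one-form on a smooth projective surface. We call an irreducible curve \emph{invariant} if $\vartheta$ pulls back to zero on its normalization. Rational curves are invariant. For a point $p$, we write $u_p$ for the local primitive of $\vartheta$ that vanishes at $p$.

\begin{prop}\label{prop:zeros}
Let $U$, $(X,D)$ and $P$ be as in Proposition \ref{prop:minimal}, and let $\vartheta\ne0$ be a holomorphic one-form on $X$. Regard $\vartheta$ as a section of $\Omega^1_X(\log D)$, with zero set $Z$ and divisor of zeros $\Gamma$. Then:
\begin{enumerate}
\item the curves in $Z$ are invariant, and $Z$ contains every invariant component of $D$;
\item $Z$ has at most $\chi(U)$ connected components;
\item $P\cdot\Gamma\le\chi(U)$.
\end{enumerate}
\end{prop}
\begin{proof}
Near a general point of a component $(x=0)$ of $D$, we have
\[\vartheta=a\,dx+b\,dy=ax\,\frac{dx}{x}+b\,dy.\]
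This component lies in $Z$ if and only if $x$ divides $b$, that is, if and only if it is invariant. The other curves in $Z$ are clearly invariant, so (1) holds.

In particular, the chains in the support of $N$ lie in $Z$. Let $T$ be a component of such a chain. At a general point $p\in T$ we can choose coordinates with $T=(x=0)$ and $u_p=x^e$. Then $\vartheta=ex^e\,dx/x$. So the section $s$ of $\Omega_X^1(\log D)(-\Gamma)$ induced by $\vartheta$ has nonzero residue along $T$. This residue is a section of $\cO_T(-\Gamma)$, and hence
\begin{equation}\label{eq:antinef}
\Gamma\cdot T\le0.
\end{equation}

The section $s$ has isolated zeros. For a connected component $A$ of $Z$, let $\ell_A$ be the length of the zero scheme of $s$ on $A$, and let $\Gamma_A$ be the part of $\Gamma$ supported on $A$. Computing $c_2(\Omega_X^1(\log D)(-\Gamma))$, we get
\[\chi(X\setminus D)=\sum_A\varepsilon_A,\qquad
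\varepsilon_A:=\ell_A+(K_X+D)\cdot\Gamma_A-\Gamma_A^2\in\Z.\]
It suffices to show that $\varepsilon_A\ge P\cdot\Gamma_A$ and $\varepsilon_A>0$.

Let $\pi$ be the contraction of the chains, and put $\Gamma'=\pi^*\pi_*\Gamma_A$. This is an effective $\Q$-divisor supported on $A$, and $\Gamma_A-\Gamma'$ is supported on the chains in $A$. For each of these chains set $a_i=-\Gamma\cdot T_i$, which is a nonnegative integer by \eqref{eq:antinef}. Then
\begin{equation}\label{eq:eps}
\varepsilon_A=\ell_A+P\cdot\Gamma_A-(\Gamma')^2
+\sum_{\text{chains in }A}\Big(\sum_{i,j}\mu_{ij}a_ia_j-\sum_i\mu_{1i}a_i\Big).
\end{equation}
Each expression in large parentheses is nonnegative by Proposition \ref{prop:minimal}(3). The real $(1,1)$-class of $\sqrt{-1}\,\vartheta\wedge\bar\vartheta$ is nonzero, has square zero, and is orthogonal to all invariant curves. By the Hodge index theorem, $(\Gamma')^2\le0$. Thus all terms of \eqref{eq:eps} are nonnegative, and $\varepsilon_A\ge P\cdot\Gamma_A$.

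Suppose that $\varepsilon_A=0$. Then $P\cdot\Gamma'=(\Gamma')^2=0$. As $P^2>0$, the Hodge index theorem gives $\Gamma'=0$. So $A$ is a point or a single chain. In the first case $\ell_A>0$, a contradiction. In the second case the $a_i$ are not all zero, since $\Gamma_A\ne0$. The last term of \eqref{eq:eps} can then vanish only if one $a_i$ equals $1$, the others are zero, and $\mu_{ii}=\mu_{1i}$. The coefficient of $T_i$ in the integral divisor $\Gamma_A$ would be $\mu_{ii}=\mu_{1i}\in(0,1)$, which is again a contradiction.
\end{proof}

We next recall the results on foliations that we need. For a foliation $\cF$ on a smooth surface, $\cT_\cF$ denotes the saturated sheaf of vector fields tangent to $\cF$, and $K_\cF$ denotes its dual. By Seidenberg's theorem, $\cF$ acquires \emph{reduced} singularities after finitely many blow-ups of singular points. A reduced singularity has at most two separatrices, and they are smooth and transverse. Contracting invariant $(-1)$-curves for as long as the singularities stay reduced gives a \emph{relatively minimal} model \cite[Ch.~1 and 5]{Bru}.

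\begin{theorem}[Miyaoka, McQuillan, Mendes, Brunella; see {\cite[Ch.~7--9]{Bru}} and \cite{McQ}]\label{thm:fol}
Let $\cF$ be a relatively minimal foliation on a smooth projective surface.
\begin{enumerate}
\item If $K_\cF$ is pseudoeffective, then the negative part of its Zariski decomposition is supported on disjoint chains of smooth rational curves, and all its coefficients are smaller than $1$.
\item If $K_\cF$ is not big, then $\cF$ is birationally one of the following: a fibration of genus at most one; an isotrivial fibration of genus at least two; a finite quotient of a foliation generated by a global vector field with isolated zeros; a Hilbert modular foliation; or a foliation transverse to the general fiber of a rational or elliptic fibration.
\end{enumerate}
\end{theorem}

\begin{coro}\label{cor:dichotomy}
Let $\vartheta\neq0$ be a holomorphic one-form on a smooth projective surface $S$, with an invariant curve $R$ of geometric genus at least two. Let $\cF$ be the foliation defined by $\vartheta$. Then one of the following holds.
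\begin{enumerate}
\item There are birational morphisms of smooth projective surfaces $S\leftarrow W\to W_0$, the first being an isomorphism over the locus where $\vartheta\ne0$, such that $H^1(W_0,\cT_\cF)=0$ and, at every $p\in W_0$, we have $u_p=x^ay^b$ in suitable formal coordinates.
\item $\vartheta$ is the pullback of a holomorphic one-form under an isotrivial fibration $S\to\Sigma$ with connected fibers of genus at least two.
\end{enumerate}
\end{coro}
\begin{proof}
Let $W\to S$ be a reduction of the singularities of $\cF$, and let $W\to W_0$ be a relatively minimal model. On $W_0$, the branches of $(u_p=0)$ are local leaves or separatrices, so $u_p$ is a monomial in suitable coordinates. If $K_\cF$ is big, it is the round-up of its positive part by Theorem \ref{thm:fol}(1). Kawamata--Viehweg vanishing then gives (1).

Otherwise we go through the list in Theorem \ref{thm:fol}(2). Invariant curves have geometric genus at most one for fibrations of genus at most one and for quotients of foliations generated by vector fields. They are rational for Hilbert modular foliations. So $R$ rules out these cases. The foliation cannot be transverse to a rational fibration, since rational curves are invariant.

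Suppose that $\cF$ is transverse to the general fiber of an elliptic fibration. Then $R$ dominates the base. After base change to a small open subset $R^\circ\subset R$, the fibration has a section, and $\vartheta$ restricts to a nonzero form on each fiber. Its periods are constant because $d\vartheta=0$. So the Weierstrass equation is constant, and the family is $E\times R^\circ$, with $\vartheta$ restricting to a fixed form $dw$ on $E$. The form $\vartheta-dw$ comes from $R^\circ$ and vanishes on the zero section, so it is zero. The general leaves of $\cF$ are thus algebraic and dominated by $R$. They are the fibers of a fibration in which $R$ is vertical, so their genus is at least that of $R$. Hence they are all isomorphic to the normalization of $R$.

In all remaining cases, $\cF$ is therefore an isotrivial fibration of genus at least two. The form $\vartheta$ vanishes on the fibers, so it comes from the base $\Sigma$. In particular $g(\Sigma)\ge1$, and $S\dashrightarrow\Sigma$ is a morphism.
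\end{proof}

\section{Proof of the main result}
Theorem \ref{thm:main} is trivial for $g\le3$, since then $\dim M_g\le2g$. From now on we assume $g\ge4$, so that $C$ has degree $d\ge5$. We set
\[b=b_1(C),\qquad U=\P^2\setminus C,\qquad\text{so that}\quad\chi(U)=b+1.\]
By Wakabayashi's theorem \cite{Wak}, the complement of an irreducible plane curve of degree at least four and geometric genus at least one is of log general type. Let $(X,D)$ be the minimal completion obtained from a log resolution of $(\P^2,C)$ by Proposition \ref{prop:minimal}. The curve $\wt C$ is a component of $D$.

Let $f(x,y)$ be an affine equation of $C$, and put $n=d/\gcd(d,3)>1$. We define
\[\K=\C(x,y)(z),\qquad z^n=f^{3n/d},\qquad \omega=\frac{dx\wedge dy}{z}.\]
The integer $3n/d$ is prime to $n$. So $\K/\C(x,y)$ is a cyclic extension of degree $n$, totally ramified along $C$ and unramified over $U$. Let $G$ be its Galois group, and let $\zeta\colon G\to\C^*$ be the faithful character given by $\sigma(z)=\zeta(\sigma)z$. The pluricanonical form $\omega^{\otimes n}$ is defined on $\P^2$, and its divisor is $-(3n/d)C$.

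Let $\cL$ be the sheaf on $X$ of elements $e\in z\,\C(x,y)$ such that $e\omega$ is a regular two-form. Then $\cL\simeq\cO_X(K_X)$. If $e$ is a local generator, the rational function $e^n$ has its zeros and poles on $D$. Hence $de/e$ is a logarithmic form, and logarithmic lifts preserve $\cL$. In particular, exterior differentiation gives a map
\begin{equation}\label{eq:d}
d\colon H^0\big(X,\Omega^1_X(\log D)\otimes\cL\big)\longrightarrow
H^0\big(X,\Omega^2_X(\log D)\otimes\cL\big)\simeq H^0(X,2K_X+D).
\end{equation}
We denote its kernel by $V$. The following estimate already proves the theorem when $V=0$.

\begin{prop}\label{prop:first}
We have $\td(\wt C)\le b+\dim V$.
\end{prop}
\begin{proof}
Logarithmic lifts restrict to $\wt C$, so $\kappa_{\wt C}$ factors through $\kappa_{X,D}$. By Lemma \ref{lm:rank}, Corollary \ref{cor:RR} and \eqref{eq:d},
\[\td(\wt C)\le h^1\big(\cT_X(-\log D)\big)\le\chi(X\setminus D)-1+\dim V\le b+\dim V.\qedhere\]
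\end{proof}

For the rest of the paper we assume $V\neq0$. We view its elements as closed rational one-forms of the field $\K$. The group $G$ acts on them by $\zeta$.

\begin{lemma}\label{lm:holomorphic}
Every $\vartheta\in V$ is holomorphic on every smooth projective model of $\K$.
\end{lemma}
\begin{proof}
We apply Lemma \ref{lm:extend} to the normalization of $\P^2$ in $\K$. We must check that $\vartheta$ is regular along each prime divisor $E'$ lying over a curve $E\subset\P^2$. Near the generic point of the center of $E$ on $X$, write $\vartheta=e\eta$, where $e$ generates $\cL$ and $\eta$ is logarithmic. The form $\eta$ has at most a simple pole along $E'$.

If $E=C$, then $e$ vanishes along $E'$, as $e^n$ has order $3n/d$ along $C$. If $E$ is contracted on $X$, then the two-form $e\omega$ vanishes along $E$, while $\omega$ has neither a zero nor a pole along $E'$. So $e$ again vanishes along $E'$. In all other cases $E$ is a curve on $X$ not contained in $D$, and both $e$ and $\eta$ are regular along $E'$.
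\end{proof}

The next lemma chooses an element of $V$ that is horizontal for the Gauss--Manin connection in sufficiently many directions.

\begin{lemma}\label{lm:flat}
There are a nonzero $\vartheta\in V$ and a subspace $\fD\subset\Der(\C)$ with
\[\dim\kappa_{\wt C}(\fD)=\td(\wt C),\]
together with a $\C$-linear map $\psi$, with values in $\K$, on the space of all lifts to $\K$ of elements of $\fD$, such that:
\begin{enumerate}
\item $\psi(v)=\vartheta(v)$ for every rational vector field $v$;
\item $d\psi(\delta)=\Lie_\delta\vartheta$;
\item $\sigma(\psi(\delta))=\zeta(\sigma)\,\psi(\sigma\delta\sigma^{-1})$ for every $\sigma\in G$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\vartheta\in V$ and $\partial\in\Der(\C)$ be arbitrary, and choose logarithmic lifts $\delta_i$ of $\partial$ on an open cover of $X$. The elements $\vartheta(\delta_i-\delta_j)$ form a cocycle with values in $\cL$. As $X$ is rational, $H^0(X,\cL)=H^1(X,\cL)=0$. Hence there are unique local sections $\psi_i$ of $\cL$ with
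\[\vartheta(\delta_i-\delta_j)=\psi_i-\psi_j.\]
For any lift $\delta$ of $\partial$ to $\K$, put
\[\psi(\delta)=\psi_i+\vartheta(\delta-\delta_i).\]
This is independent of $i$ and of the choice of the $\delta_i$, and it is linear in $\delta$. It satisfies (1). It also satisfies (3), because the extension of $\delta_i$ to $\K$ commutes with $G$.

By Cartan's formula, the closed form
\[\nabla_\partial\vartheta:=\Lie_\delta\vartheta-d\psi(\delta)\]
does not depend on the lift $\delta$. Taking $\delta=\delta_i$ shows that it is a section of $\Omega_X^1(\log D)\otimes\cL$, so it lies in $V$. The operator $\nabla_\partial\colon V\to V$ is additive and linear in $\partial$, and
\[\nabla_\partial(t\vartheta)=\partial(t)\vartheta+t\nabla_\partial\vartheta\qquad(t\in\C).\]

Choose a basis $\vartheta_1,\dots,\vartheta_h$ of $V$. Let $k\subset\C$ be a finitely generated field over which $f$, the birational map $X\dashrightarrow\P^2$, the components of $D$ and this basis are defined. If $\partial|_k=0$, the global lift $1\otimes\partial$ kills every $\vartheta_j$. So $\nabla_\partial\vartheta_j$ depends only on $\partial|_k$. Take $t_1,\dots,t_h\in\C$ algebraically independent over $k$, and set
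\[\vartheta=\sum_jt_j\vartheta_j,\qquad\fD=\{\partial\in\Der(\C)\mid\nabla_\partial\vartheta=0\}.\]
Then (2) holds for lifts of elements of $\fD$. Every derivation $k\to\C$ extends to an element of $\fD$, because we are free to prescribe the values $\partial(t_j)$ so that $\sum_j\partial(t_j)\vartheta_j=-\sum_jt_j\nabla_\partial\vartheta_j$. Since $\kappa_{\wt C}(\partial)$ depends only on $\partial|_k$, Lemma \ref{lm:rank} gives $\dim\kappa_{\wt C}(\fD)=\td(\wt C)$.
\end{proof}

We fix $\vartheta$, $\fD$ and $\psi$ as in the lemma. Let $p$ be a point on a smooth projective model of $\K$, and let $\delta$ be a lift of $\partial\in\fD$ that is regular at $p$. The form $d\psi(\delta)=\Lie_\delta\vartheta=d(\delta u_p)$ is regular at $p$. Hence $\psi(\delta)$ is regular at $p$, and in the completed local ring we have
\begin{equation}\label{eq:c}
\psi(\delta)=\delta u_p+c_\partial(p)\qquad\text{for some }c_\partial(p)\in\C.
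\end{equation}
By Lemma \ref{lm:flat}(1), $c_\partial(p)$ is independent of $\delta$, and it is linear in $\partial$. It plays the role of the derivative along $\partial$ of the abelian integral $\int^p\vartheta$.

\begin{lemma}\label{lm:c}
The function $c_\partial$ is compatible with birational morphisms of smooth projective models, and it is constant on every invariant curve.
\end{lemma}
\begin{proof}
For the first assertion it suffices to consider the blow-up of a point $p$. The lift $\delta$ that kills a system of coordinates centered at $p$ is regular at every point $p'$ over $p$, and $u_{p'}$ is the pullback of $u_p$. So \eqref{eq:c} gives $c_\partial(p')=c_\partial(p)$.

For the second assertion we may now assume that the invariant curve $E$ is smooth. Choose a Zariski open set with coordinates $x,y$ such that $E=(x=0)$, and let $\delta$ kill $x$ and $y$. At each point $p\in E$ of this set, $x$ divides $u_p$ and hence $\delta u_p$. By \eqref{eq:c}, the rational function $\psi(\delta)|_E$ is the constant $c_\partial(p)$. Thus $c_\partial$ is locally constant on $E$.
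\end{proof}

The normalization $U'$ of $U$ in $\K$ is a finite \'etale cover of $U$. It is therefore affine and of log general type, with $\chi(U')=n(b+1)$. Let $(S,\Delta)$ be a $G$-equivariant minimal completion associated with $U'$. The component $R$ of $\Delta$ lying over $C$ is isomorphic to $\wt C$, and $G$ fixes it pointwise. Since $\zeta$ is nontrivial, $R$ is invariant. So Corollary \ref{cor:dichotomy} applies to $(S,\vartheta)$, and we treat its two cases in turn.

\begin{lemma}\label{lm:big}
In case (1) of Corollary \ref{cor:dichotomy}, we have $\td(\wt C)\le b$.
\end{lemma}
\begin{proof}
Let $Z\subset S$ be the zero set of $\vartheta$ as a section of $\Omega^1_S(\log\Delta)$. It contains $R$ and all zeros of $\vartheta$ as an ordinary one-form. By Proposition \ref{prop:zeros}, it has at most $n(b+1)$ connected components. The component containing $R$ is $G$-stable. So $G$ has at most $b$ free orbits on the set of components.

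By Proposition \ref{prop:zeros}(1) and Lemma \ref{lm:c}, $c_\partial$ is constant on each component. By Lemma \ref{lm:flat}(3), translating a point by a nontrivial element of $G$ multiplies $c_\partial$ by a nontrivial root of unity. Hence $c_\partial$ vanishes on every component with nontrivial stabilizer, and its vanishing on a free orbit is a single linear condition. Therefore
\[\fD_0=\{\partial\in\fD\mid c_\partial=0\text{ on }Z\}\]
has codimension at most $b$ in $\fD$. It remains to prove that $\kappa_{\wt C}(\fD_0)=0$.

Let $\partial\in\fD_0$. Any point of $W$ over a zero of $\vartheta$ on $W_0$ is itself a zero of $\vartheta$, so it maps into $Z$. By Lemma \ref{lm:c}, $c_\partial$ vanishes at all zeros of $\vartheta$ on $W_0$, and also along the strict transform $R_0\subset W_0$ of $R$.

We claim that near each $p\in W_0$ there is a regular lift $\delta$ of $\partial$ with $\psi(\delta)=0$. Start with any lift $\delta$ regular at $p$. It is enough to show that $\psi(\delta)=\vartheta(v)$ for a vector field $v$ regular at $p$, since we can then replace $\delta$ by $\delta-v$. This is clear if $\vartheta(p)\ne0$. If $\vartheta(p)=0$, write $u_p=x^iy^j$. Then \eqref{eq:c} gives
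\[\psi(\delta)=\delta u_p=\frac{\partial u_p}{\partial x}\,\delta x+\frac{\partial u_p}{\partial y}\,\delta y.\]
So $\psi(\delta)$ lies in the ideal of the completed local ring generated by the coefficients of $\vartheta$. By faithful flatness, the same holds in $\cO_{W_0,p}$. This proves the claim.

The differences of these local lifts form a cocycle with values in $\cT_\cF=\ker\vartheta$. As $H^1(W_0,\cT_\cF)=0$, there is a lift $\delta$ of $\partial$ that is regular on all of $W_0$ and satisfies $\psi(\delta)=0$. At a point $p\in R_0$, equation \eqref{eq:c} now gives $\delta u_p=0$. Since $u_p$ is a monomial, $\delta$ preserves the ideal of each formal branch of $(u_p=0)$, and in particular of each branch of $R_0$. Thus $\delta$ induces an everywhere regular lift of $\partial$ on the normalization $\wt C$ of $R_0$. This means that $\kappa_{\wt C}(\partial)=0$.
\end{proof}

\begin{lemma}\label{lm:isotrivial}
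In case (2) of Corollary \ref{cor:dichotomy}, we have $\td(\wt C)\le b$.
\end{lemma}
\begin{proof}
Let $F$ be the general fiber of $S\to\Sigma$. The group $G$ preserves the fibration. It acts faithfully on $\Sigma$, since it acts on $\vartheta$ by a faithful character. Hence $\K$ is the compositum of $\C(x,y)$ and $\C(\Sigma)$, and we obtain an isotrivial pencil
\[\varphi\colon\P^2\dashrightarrow\Sigma/G=\P^1\]
whose general member is irreducible and birational to $F$. As $R$ is invariant, $C$ is a component of the member over some point $t_0\in\P^1$. Let $a$ be its multiplicity in that member.

We first prove that
\begin{equation}\label{eq:even}
b+1\ge\tfrac25\big(2g(F)-2\big)\qquad\text{if $a$ is even.}
\end{equation}
Let $e_t$ be the ramification index of $\Sigma\to\P^1$ over $t$. Along a component of multiplicity $a'$ of the member over $t$, the extension $\K/\C(x,y)$ has ramification index $e_t/\gcd(e_t,a')$. It follows that $e_{t_0}=n$ and $\gcd(a,n)=1$, and that for $t\ne t_0$ the member over $t$ is divisible by $e_t$.

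The complement of the base points of $\varphi$ is simply connected. Since the general fiber is connected, its fundamental group surjects onto that of the orbifold $\P^1$ with multiplicities $e_t$ at the points $t\ne t_0$. So this orbifold group is trivial. Hence there are at most two branch points besides $t_0$, and their indices are coprime. There are exactly two, because $g(\Sigma)\ge1$. If their indices are $p$ and $q$, then $n=pq$, as their inertia groups generate $G$. If $a$ is even, then $p$ and $q$ are odd, and the Riemann--Hurwitz formula gives
\[2g(\Sigma)-2=n\Big(1-\frac1p-\frac1q-\frac1{pq}\Big)
\ge n\Big(1-\frac13-\frac15-\frac1{15}\Big)=\frac{2n}5.\]
Now apply Proposition \ref{prop:zeros}(3) on $(S,\Delta)$, where $K_S+\Delta=P+N$. The divisor $\Gamma$ contains the pullback of an effective canonical divisor of $\Sigma$. The components of $N$ are rational and hence vertical, so $P\cdot F=(K_S+\Delta)\cdot F\ge2g(F)-2$. Thus
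\[n(b+1)\ge P\cdot\Gamma\ge\big(2g(\Sigma)-2\big)\big(2g(F)-2\big),\]
and \eqref{eq:even} follows.

Since $\varphi$ is isotrivial, it is birational to the projection $(F\times\Sigma')/\Lambda\to\Sigma'/\Lambda$, where $\Lambda$ is a finite group acting faithfully on $F$ and on a smooth curve $\Sigma'$ \cite{Ser}. This surface has quotient singularities, so the nonrational curve $C$ is not contracted on it. Hence $\wt C=F/H$, where $H\subset\Lambda$ is the stabilizer of a point of $\Sigma'$ over $t_0$. The group $H$ is cyclic of order $a$. The curve $F/\Lambda$ is dominated by $\P^2$, so we get a covering
\[\wt C=F/H\longrightarrow F/\Lambda=\P^1\]
of degree $m=[\Lambda:H]$. Let $r$ be the number of its branch points. By the Riemann existence theorem, $\td(\wt C)\le r-3$. It therefore suffices to derive a contradiction from
\begin{equation}\label{eq:r}
r\ge b+4\ge2g+4.
\end{equation}

Let $\bar\Lambda$ and $\bar H$ be the images of $\Lambda$ and $H$ in the permutation group of $\Lambda/H$. A nontrivial element $\sigma\in\bar\Lambda$ fixes at most $m/2$ points. Indeed, we may assume that $\sigma\in\bar H$. Since $\bar H$ is cyclic, $\sigma$ fixes $\lambda\bar H$ exactly when $\lambda$ normalizes $\langle\sigma\rangle$. This normalizer is a proper subgroup, because $\bar H$ contains no nontrivial normal subgroup of $\bar\Lambda$. So each branch point contributes at least $m/4$ to the degree of the ramification divisor. If no local monodromy were a transposition, each would also contribute at least $2$. Since $r\ge8$, we would obtain
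\[2g-2\ge-2m+r\max\{2,m/4\}\ge2r-16\ge4g-8,\]
contrary to $g\ge4$.

Thus some local monodromy is a transposition. We have $m\ge3$, because $m=2$ would give $r=2g+2$. So this transposition has a fixed point, and $a$ is even. In particular, $|\Lambda|=am\ge6$. The Galois covering $F\to\P^1$ has at least $r$ branch points, so \eqref{eq:r} gives
\[2g(F)-2\ge|\Lambda|\Big(\frac r2-2\Big)\ge3b.\]
By \eqref{eq:even}, we conclude that $b+1\ge6b/5$, that is, $b\le5$. This contradicts $b\ge2g\ge8$.
\end{proof}

Proposition \ref{prop:first} gives $\td(\wt C)\le b_1(C)$ when $V=0$, and Lemmas \ref{lm:big} and \ref{lm:isotrivial} give it when $V\ne0$. This proves Theorem \ref{thm:main}.

\end{document}
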